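\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\setm}{\setminus}
\newcommand{\A}{\mathcal A}
\newcommand{\bg}{\bar\gamma}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\step}[1]{\vspace{2mm}\noindent{\bf #1}}

\title{Scattered spaces with prescribed cardinal sequences of length $<\om_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\footnotetext[1]{2020 {\em Mathematics Subject Classification}. 54A25, 54A35, 54G12, 03E35.
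\\ \hspace*{5mm}{\em Keywords and phrases}. Locally compact scattered space, cardinal sequence, side conditions, walks on ordinals.}

\begin{abstract}
We construct locally compact scattered spaces (LCS spaces, in short) with prescribed cardinal sequences. We force, with finite conditions, one LCS space of height $\om_3$ and another one along a Kurepa tree, and we prove a stepping up theorem by which other spaces can be assembled from these two. We obtain that it is relatively consistent with ZFC that $2^\om$ is as large as we wish and the following statements hold:

\vspace{1mm}
(1) A sequence $f$ of length $<\om_3$ of infinite cardinals $\le 2^\om$ is the cardinal sequence of an LCS space if and only if $f(\be)=\om$ whenever $\cf(\be)=\om_2$ and $f$ takes the value $\om$ cofinally often below $\be$.

\vspace{1mm}
(2) A sequence $f$ of length $<\om_4$ of infinite cardinals $\le 2^\om$ is the cardinal sequence of an LCS space provided that $f(\be)\le\liminf_{\al\to\be}f(\al)$ whenever $\cf(\be)\ge\om_2$.

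\vspace{1mm}
The condition in (1) is necessary in ZFC. From (2) we get a complete description of the possible sets of countable levels for every height below $\om_4$.
\end{abstract}

\maketitle

\section{Introduction}

For a scattered space $X$ we denote by $I_\al(X)$ its $\al$-th Cantor-Bendixson level. The {\em height} of $X$ is the least $\al$ with $I_\al(X)=\emptyset$. By an {\em LCS space} we mean a locally compact, scattered, Hausdorff space. A {\em cone on} a point $x$ is a compact open neighbourhood of $x$ whose other points have smaller level than $x$. A sequence $f$ of infinite cardinals of length $\eta$ is a {\em cardinal sequence} if there is an LCS space $X$ of height $\eta$ with $|I_\al(X)|=f(\al)$ for all $\al<\eta$. If $f$ is constant with value $\om$, we call $X$ {\em thin}. The basic problem of the subject is to determine the cardinal sequences.

This problem has been solved in ZFC for length $\le\om_1$ in \cite{JW06}, and under GCH for length $<\om_2$ in \cite{JSW}. Thin spaces of every height $<\om_2$ exist in ZFC \cite{JW78}. Baumgartner and Shelah \cite{BS} forced a thin space of height $\om_2$, and Mart\'{\i}nez \cite{Ma} forced thin spaces of all heights $<\om_3$. Soukup \cite{So} showed that, consistently, $2^\om$ is large and every sequence of length $\om_2$ of infinite cardinals $\le2^\om$ is a cardinal sequence. Mart\'{\i}nez and Soukup \cite{MS1} extended this to the sequences of length $<\om_3$ that take the value $\om$ at all ordinals of cofinality $\om_2$. In \cite{MS2} they treated sequences with values $\ge\kappa$ and of a fixed length $<\kappa^{++}$, for regular $\kappa$. In \cite{MS3} they obtained locally Lindel\"of scattered P-spaces of width $\om_1$ and of all heights $<\om_4$. In each of these constructions the height is less than the third successor of the smallest width. The case of width $\om$ and height $\om_3$ is posed as a problem in \cite{JSSS}.

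\vspace{1mm}
We ask which restrictions ZFC puts on a cardinal sequence apart from the size of the continuum. For a limit ordinal $\be$ below the length of $f$, let $\ell_f(\be)$ be the least cardinal $\mu$ such that $\{\al<\be:f(\al)\le\mu\}$ is unbounded in $\be$. We say that $f$ {\em jumps at} $\be$ if $f(\be)>\ell_f(\be)$, and we put
$$J_f=\{\be:\cf(\be)\ge\om_2\text{ and $f$ jumps at }\be\}.$$
The following restriction is known (see \cite{MS1} for the case $\ell_f(\be)=\om$).

\begin{proposition}\label{nec}
If a cardinal sequence $f$ jumps at $\be$, then $\cf(\be)\le\ell_f(\be)^+$.
\end{proposition}

\begin{proof}
Let $\mu=\ell_f(\be)$, and take cones on $\mu^+$ points of level $\be$. Any two of them intersect in a compact set whose levels are bounded below $\be$. If $\cf(\be)>\mu^+$, these cones have pairwise disjoint non-empty traces on some level of size $\le\mu$, which is impossible.
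\end{proof}

Our main result says that, in a wide range, there is no other restriction.

\begin{theorem}\label{main}
Assume $V=L$, and let $\la\ge\om_3$ be regular. Then there is a cardinal-preserving generic extension in which $2^\om=\la$ and the following holds. A sequence $f$ of length $\eta<\om_4$ of infinite cardinals $\le\la$ is a cardinal sequence provided that:
\begin{enumerate}[(a)]
\item $\cf(\be)\le\ell_f(\be)^+$ for every $\be\in J_f$;
\item $f(\be)\le\om_3$ for every $\be\in J_f$ of cofinality $\om_3$;
\item $J_f\cap\ga$ is non-stationary in $\ga$ for every $\ga\le\eta$ of cofinality $\om_3$.
\end{enumerate}
\end{theorem}

\begin{corollary}
The following statements hold in the extension of Theorem \ref{main}.
\begin{enumerate}[(1)]
\item A sequence $f$ of length $<\om_3$ of infinite cardinals $\le2^\om$ is a cardinal sequence if and only if $\ell_f(\be)>\om$ for every $\be\in J_f$.
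\item Let $\eta<\om_4$, $A\subseteq\eta$ and $\om<\mu\le2^\om$. The sequence with value $\om$ on $A$ and value $\mu$ on $\eta\setm A$ is a cardinal sequence if and only if $A$ contains every $\be<\eta$ of cofinality $\ge\om_2$ in which it is cofinal.
\item If $\la=\om_3$, then a sequence $f$ with $f(0)=\om$ that satisfies (c) is a cardinal sequence if and only if it has length $<\om_4$, has values $\le\om_3$, and satisfies (a).
\end{enumerate}
\end{corollary}

The corollary is immediate from Proposition \ref{nec} and Theorem \ref{main}. For (3), recall that an LCS space with countably many isolated points has size $\le2^\om$. Statement (2) includes thin spaces of height $\om_3$ as the simplest new case. For lengths $\ge\om_3$ our characterization is not complete: we do not know whether (b) and (c) can be omitted.

\vspace{1mm}
We use countable elementary submodels as side conditions, a method due to Todorcevic. It was applied to thin spaces of height $\om_2$ by Asper\'o and Bagaria (see \cite{MW}) and by Veli\v{c}kovi\'c and Venturi \cite{VV}. The idea of making such models cohere by means of a square sequence is taken from Mitchell \cite{Mi}. In contrast with \cite{BS}, our cones do not come from a partial order. They are defined by composing maps along the walks of \cite{To}, and this gives the $\om_2$-chain condition without a $\Delta$-function. The stepping up theorem follows the pattern of \cite[Section 3]{MS3}.

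\section{Cones, walks and models}

A {\em cone system} is a set $X$ together with an ordinal $\lev(x)$ and a set $U(x)\subseteq X$ for each $x\in X$, such that $x\in U(x)$ and the other points of $U(x)$ have smaller level. The {\em type} of $u$ over $F\subseteq X$ is $\{x\in F:u\in U(x)\}$. We use a dummy symbol $*$, whose type is always empty. We say that $F$ is {\em full} in $X$ if every $u\in X$ has the same type over $F$ as some $v\in F\cup\{*\}$. This $v$ is unique. A cone system $X'$ {\em extends} $X$ if $X\subseteq X'$, the levels and cones of $X$ are induced by those of $X'$, and $X$ is full in $X'$. This relation is transitive.

\begin{lemma}\label{top}
Let $X$ be a cone system such that:
\begin{enumerate}[(i)]
\item every finite subset of $X$ is contained in a finite full set;
\item if $x\in X$, $\al<\lev(x)$ and $F\subseteq X$ is finite, then some point of level $\al$ has the same type over $F$ as $x$.
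\end{enumerate}
Give $X$ the topology generated by the sets $U(x)$ and their complements. Then $X$ is an LCS space, $U(x)$ is a cone on $x$, and $I_\al(X)=\{x:\lev(x)=\al\}$.
\end{lemma}

\begin{proof}
Clearly $X$ is Hausdorff. Let $\mathcal U$ be an ultrafilter on $X$ containing some set $U(x)$, and choose such an $x$ of least level. Let $F\ni x$ be finite and full. Then $\mathcal U$-almost all points have the same type over $F$ as some $v\in F$. Since $v\in U(x)$ and $U(v)\in\mathcal U$, we have $v=x$. By (i), $\mathcal U$ converges to $x$. So every $U(x)$ is compact. By (ii), each point lies in the closure of every lower level, and the last assertion follows by induction.
\end{proof}

Conditions (i) and (ii) remain true in any generic extension.

\vspace{2mm}
Until the end of Section 4 we assume that $\la=\la^\om\ge\om_3$ and that the following holds.

\vspace{1mm}
\noindent (H) $\square_{\om_1}$ and $\square_{\om_2}$ hold, and there are functions $g_\nu:\om_1\to\om$, for $\nu<\la$, any two of which agree only on a bounded set.

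\vspace{1mm}
Fix a $\square_{\om_1}$-sequence $\langle c_j\rangle$ and a $\square_{\om_2}$-sequence $\langle C_\ga\rangle$, and put $C_{\ga+1}=\{\ga\}$. We write $o(\ga)=\otp(C_\ga)$. We write $C_\ga(j)$ for the $j$-th element of $C_\ga$, with $C_\ga(o(\ga))=\ga$. The notation $\be\trianglelefteq\ga$ means that $\be=\ga$ or $\be$ is a limit point of $C_\ga$; in this case $C_\be=C_\ga\cap\be$. An ordinal $\ga<\om_3$ is {\em long} if $\cf(\ga)=\om_2$. If $\be$ is long and $\be\trianglelefteq\ga$, then $\be=\ga$.

The {\em walk} from $\ga$ to $\al\le\ga$ goes from $\ga$ to $\min(C_\ga\setm\al)$, and continues in the same way until it reaches $\al$. We often use the following observation.

\vspace{1mm}
\noindent ($\dagger$) Let $\al<\be\le\ga$, with $\be$ a limit ordinal, and let $\ga_1$ be the first ordinal on the walk from $\ga$ to $\be$ with $\be\trianglelefteq\ga_1$. Suppose that $C_\de\cap[\al,\be)=\emptyset$ for every $\de$ before $\ga_1$ on this walk. Then the walk from $\ga$ to $\al$ follows this walk as far as $\ga_1$, and next goes to $\min(C_\be\setm\al)$.

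\vspace{2mm}
Let $\mathfrak A$ be $(H(\la^+),\in)$ expanded by the objects fixed above. Suppose that $K$ is the trace on $\la$ of an elementary submodel of $\mathfrak A$. Put $Y_K=K\cap\om_2$ and $s=\sup(K\cap\om_3)$. We call $K$ a {\em model} if $o(s)=\sup Y_K$, $C_s(j)\in K$ for all $j\in Y_K$, and one of the following holds:
\begin{itemize}
\item $K$ is countable, and $c_{\sup Y_K}$ is a subset of $K$ of order type $\ep_K:=K\cap\om_1$;
\item $|K|=\om_1$, and $Y_K$ is an ordinal of cofinality $\om_1$.
\end{itemize}

For large regular $\chi$, every element of $H(\chi)$ belongs to some $Q^*\prec H(\chi)$, of either size, such that $\mathfrak A\in Q^*$ and $Q^*\cap\la$ is a model. Indeed, take $P\prec H(\chi)$ of size $\om_2$ such that $P\cap\om_3$ is a long ordinal $\eta$. Take $M\prec(P,\in,C_\eta)$ of size $\om_1$ such that $M\cap\om_2$ is an ordinal $\de$ of cofinality $\om_1$. Finally, take a countable $N\prec(M,\in,C_\eta\cap M,c_\de)$. By coherence, $M\cap\la$ and $N\cap\la$ are models.

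For a model $K$ and $\al<\om_3$, let $n_K(\al)$ be the least element of $(K\cap\om_3)\cup\{\om_3\}$ that is $\ge\al$. If $\al\notin K$, the interval $[\sup(K\cap\al),n_K(\al))$ is a {\em $K$-gap}. Its endpoints are called its {\em start} and its {\em end}. If $\al\notin K$, $\ga\in K$ and $\be=n_K(\al)\le\ga$, then ($\dagger$) applies, and the walk from $\ga$ to $\be$ lies in $K$.

\begin{lemma}\label{geo}
Let $K$ and $Q$ be models.
\begin{enumerate}[(1)]
\item Let $\ga<\om_3$ be an element or a limit point of $K$. Then $K\cap C_\ga=\{C_\ga(j):j\in Y_K\cap o(\ga)\}$, and $\min(C_\ga\setm\xi)\in K$ for $\xi\in K\cap\ga$.
\item Let $[\bg,\ga_0)$ be a $Q$-gap. Then $o(\bg)$ is the start of a $Q$-gap. If $\ga_0<\om_3$, then $\bg\trianglelefteq\ga_0$ and $\cf(\ga_0)>|Q|$.
\item If $K$ and $Q$ are countable and $\ep_Q\le\ep_K$, then $Y_K\cap Y_Q$ is an initial segment of $Y_Q$.
\item If $K$ is countable and cofinal in the start $\bg$ of a $Q$-gap, then $Q$ is countable, $\ep_Q\le\ep_K$ and $Y_Q\cap o(\bg)\subseteq Y_K$. Hence $Q\cap C_{\bg}\subseteq K$.
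\end{enumerate}
\end{lemma}

\begin{proof}
Statements (1) and (2) follow from elementarity and coherence; at $\sup(K\cap\om_3)$ we use the definition of a model. For (3), if $j\in Y_K\cap Y_Q$, then some map from $\om_1$ onto $j$ is definable from $j$.

The same arguments show that if $K$ is countable and $j$ is a limit point of $Y_K$, then $c_j\subseteq K$ and $\otp(c_j)\le\ep_K$, with equality when $j\notin K$. In (4), $j=o(\bg)$ is a limit point of $Y_K$, so it has cofinality $\om$. Thus $Q$ is countable, $\ep_Q=\otp(c_j)\le\ep_K$ and $c_j\subseteq K\cap Q$. Now apply (3).
\end{proof}

\begin{lemma}\label{fin}
Let $\mathcal K$ be a finite set of models, and let $h(\al,\ga)$ be a finite subset of $\al+1$ for each $\al\le\ga<\om_3$. Then every finite subset of $\om_3$ is contained in a finite set closed under $h$, under $(\al,\ga)\mapsto\min(C_\ga\setm\al)$, and under the maps $n_K$, $K\in\mathcal K$ (values $\om_3$ being ignored).
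\end{lemma}

\begin{proof}
Suppose that the closure $d$ of the given set is infinite, and let $\nu$ be its largest limit point. Then $d\setm\nu$ is finite. There are arbitrarily large $\mu\in C_\nu$ that belong to every $K\in\mathcal K$ cofinal in $\nu$: if one such $K$ is countable, take $\mu=C_\nu(j)$ with $j\in c_{o(\nu)}$. Choose such a $\mu$ above all elements below $\nu$ of the following sets:
\begin{itemize}
\item the given set, and the sets $h(\al,\ga)$ for $\al,\ga\in d\setm\nu$;
\item the models in $\mathcal K$ that are bounded below $\nu$;
\item the sets $C_\ga$, for $\ga\in d\setm\nu$, that are bounded below $\nu$.
\end{itemize}
Then $d\setm(\mu,\nu)$ contains the given set and is closed under all the operations. This contradicts the choice of $\nu$.
\end{proof}

Let $Q=Q^*\cap\la$ be a model, where $Q^*\prec H(\chi)$. We say that a countable model $K$ is {\em small} (for $Q$) if $\ep_K\in Q$. Suppose that a finite set of ordinals below $\la$ has some property expressible with parameters from $Q^*$. By elementarity, it has a {\em copy} $\nu\mapsto\nu'$ inside $Q$ which has the same property, preserves the order, and fixes the ordinals in $Q$. The copies of the ordinals outside $Q$ are called {\em new}. We may require that the new ordinals avoid a given finite set.

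We may also require that {\em the new ordinals avoid finitely many given small models}. Indeed, if $K$ is small, we can ask that $g_{\nu'}(\ep_K)=g_\nu(\ep_K)$. At most one element of $K$ has this value at $\ep_K$, and we avoid that element.

\section{Construction of an LCS space of height $\om_3$ with side points}

We say that an LCS space is {\em admissible} if each point $y$ of a successor level $\xi+1$ has a cone $U(y)$ such that $U(y)\setm\{y\}$ is a disjoint union of countably many cones on points of level $\xi$.

\begin{theorem}\label{trunk}
Assume {\em (H)}. There is an $\om_1$-preserving $\om_2$-c.c.\ partial order of size $\la$ that adds an admissible LCS space $X$ of height $\om_3$ with a closed discrete subset $E$ such that:
\begin{itemize}
\item $X\setm E$ is thin of height $\om_3$;
\item $E$ has $\la$ points of level $\be$ for each non-zero $\be<\om_3$ that is not long, and has no other points.
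\end{itemize}
\end{theorem}

The {\em ordinary points} of level $\al$ are the pairs $(\al,n)$ with $n<\om$. If $\be>0$ is not long, the {\em side points} of level $\be$ are the pairs $(\be,\nu)$ with $\om\le\nu<\la$. A point belongs to a model if both its coordinates do.

Let $X$ be a finite set of points. A {\em target} is an ordinal $\ga<\om_3$ or a side point of $X$. We denote its level by $|t|$, with $|\ga|=\ga$. A {\em system} on $X$ assigns a value $w_t(u)$ to each target $t$ and each ordinary $u\in X$ of level $<|t|$. This value is $*$ or an ordinary point of $X$ of level $t$ when $t$ is an ordinal, and it is $*$ or $t$ when $t$ is a side point. We extend the notation by $w_{\lev(u)}(u)=u$ for ordinary $u$, by $w_u(u)=u$ for side points $u$, and by $w_t(u)=*$ in all other cases, including $u=*$. For ordinary $u$ of level $\al<|t|$ we require that
\begin{equation}\tag{W}
w_t(u)=w_t(w_\be(u)),\quad\text{where }\be=\min(C_{|t|}\setm\al).
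\end{equation}
So a system is given by its values for $\al\in C_{|t|}$, and these values are arbitrary. By induction, the equation in (W) holds for every $\be<|t|$ on the walk from $|t|$ to $\al$. We make $X$ a cone system by putting $U(x)=\{u:w_t(u)=x\}$, where $t=\lev(x)$ for ordinary $x$ and $t=x$ for side points $x$.

The system is {\em flat} for a model $K$ if the following holds for every ordinary $u$ of level $\al\notin K$ with $\be=n_K(\al)<\om_3$:
\begin{enumerate}[(F1)]
\item $w_t(u)=w_t(w_\be(u))$ for every target $t\in K$ with $|t|>\be$;
\item $w_t(u)\ne*$ for at most one target $t\in K$ with $|t|=\be$.
\end{enumerate}
By ($\dagger$), it is enough to check (F1) when $\al\in C_{|t|}$ and (F2) when $\al\in C_\be$. If $K$ is uncountable, then $\be$ is long, and so every system is flat for $K$.

Given flatness, let $\pi_K(u)$ be the value different from $*$ in (F2). If there is no such value, or if $n_K(\al)=\om_3$, let $\pi_K(u)=*$. Then $w_t(u)=w_t(\pi_K(u))$ for all targets $t\in K$.

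\vspace{2mm}
A condition is a triple $p=\langle\A_p,X_p,w^p\rangle$, where $\A_p$ is a finite set of countable models and $w^p$ is a system on the finite set $X_p$ that is flat for all of them. We put $q\le p$ if $\A_p\subseteq\A_q$ and the cone system of $q$ extends that of $p$. Any point can be added to a condition, with all new values equal to $*$.

\begin{lemma}\label{shadow}
Let $p$ be a condition. Let $d\subseteq\om_3$ be a finite set that contains the levels of $X_p$ and is closed under walks and under $n_K$ for $K\in\A_p$. Then there is a condition $q\le p$, with levels in $d$, such that for each $y\in X_q$ and each $\xi\in d\cap\lev(y)$ there is an ordinary point $y^\xi\in X_q$ of level $\xi$ satisfying
$$w_t(y^\xi)=w_t(y)\quad\text{whenever }|t|\ge\lev(y).$$
If $y\in X_p$, then $y^\xi$ has the same type over $X_p$ as $y$.
\end{lemma}

\begin{proof}
Add a new point $y^\xi$ for each $y\in X_p$ and $\xi\in d\cap\lev(y)$. Define $w_t(y^\xi)$ by the displayed formula if $|t|\ge\lev(y)$. Put $w_\ga(y^\xi)=y^\ga$ for $\ga\in d$ with $\xi<\ga<\lev(y)$, and let the remaining values be $*$. Put $(y^\ga)^\xi=y^\xi$.

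Consider an instance of (W), (F1) or (F2) for $u=y^\xi$. We may assume that $|t|\in d$, and so $\be\in d$. If $\be\le\lev(y)$, the instance is clear. Otherwise it is the corresponding instance for $y$, or is trivial if $y$ is a side point.
\end{proof}

\begin{lemma}\label{amal}
Let $Q^*\prec H(\chi)$ contain the partial order and a dense open set $D$, and let $Q=Q^*\cap\la$ be a model. Let $q$ be a condition, and suppose that $Q$ is uncountable or $Q\in\A_q$. Then $q$ is compatible with some $r\in D\cap Q^*$.
\end{lemma}

\begin{proof}
We may assume that $q=\langle\A,X,w\rangle\in D$.

\step{Preparation.}
Suppose first that $Q$ is countable. If $K\in\A$ is not small, then $\{n_K(j):j\in Y_Q\setm Y_K\}$ is finite. Otherwise $Y_K$ and $Y_Q$ would have a common limit point $j^*$ above a point of $Y_Q\setm Y_K$, and $c_{j^*}\subseteq K\cap Q$ would contradict Lemma \ref{geo}(3). Let $R$ be the closure of the union of these sets under the maps $n_K$, $K\in\A$. It is a finite set of limit ordinals $\le\om_2$. If $Q$ is uncountable, let $R=\emptyset$.

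By Lemma \ref{fin}, there is a finite $d\subseteq\om_3$ that contains $0$ and the levels of $X$ and is closed under the following operations:
\begin{itemize}
\item $\min(C_\ga\setm\al)$ and $\sup(C_\ga\cap\al)$;
\item $n_K(\al)$ and $\sup(K\cap\al)$, for $K\in\A\cup\{Q\}$;
\item $\ga\mapsto C_\ga(j)$, for long $\ga$ and $j\in R$.
\end{itemize}
Extending $q$, we may assume that it has the points $y^\xi$ of Lemma \ref{shadow} for this $d$.

Take a copy $d'$, $X'$, $w'$ of $d$, $X$, $w$ such that $r=\langle\A',X',w'\rangle$ belongs to $D\cap Q^*$ for some $\A'$. We require that the copy preserves cofinalities, the relations $\al\in C_\ga$ and $\be=\min(C_\ga\setm\al)$, and the relations $\al=C_\ga(j)$ for $j\in R\cap Q$. We also require that the new ordinals avoid the small members of $\A$. The members of $\A'$ are subsets of $Q$. The {\em targets of $q$} are the elements of $d$ and the side points of $X$, and similarly for $r$. Points and targets of $q$ that lie in $Q$ are called {\em root}; they are those common to $q$ and $r$. The other points and targets of $r$ are called {\em new}.

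Let $[\bg,\ga_0)$ be a $Q$-gap that meets $d$. Then $\bg\in d$, $\ga_0\in d\cup\{\om_3\}$, and $\max(d\cap\bg)\in Q$. We call the open interval $(\max(d\cap\bg),\bg)$ the {\em zone} of the gap. It contains the copies of the elements of $d\cap[\bg,\ga_0)$. The closure of $d$ gives:
\begin{enumerate}[(Z1)]
\item each $K\in\A$ either misses the zone or is cofinal in $\bg$;
\item if $\ga\in d$, then $C_\ga$ misses the zone unless $\bg\trianglelefteq\ga$.
\end{enumerate}
By (Z1), Lemma \ref{geo}(4) and the choice of the copy, if $K\in\A$ contains a new target, then $Q$ is countable and $\ep_Q\le\ep_K$.

\step{Auxiliary levels.}
A new long level $\zeta\in d'$ is {\em critical} if it belongs to some $K\in\A$ with $Y_Q\not\subseteq Y_K$. For such a $K$ put $i_K=\sup(Y_K\cap Y_Q)$, and let $i(\zeta)$ be the least of these ordinals. Put
$$L(\zeta)=\{C_\zeta(j):j\in R\setm Q,\ j>i(\zeta)\}.$$
The elements of these sets are the {\em auxiliary levels}. They lie outside $Q$. For $\xi=C_\zeta(j)\in L(\zeta)$, the ordinal $\xi^*:=n_Q(\xi)=C_\zeta(n_Q(j))$ belongs to $d'$, because $n_Q(j)\in R\cap Q$.

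\step{Claim 1.}
{\em Let $\zeta$ be critical and lie in the zone of $[\bg,\ga_0)$. Then $\ga_0<\om_3$, and:
\begin{enumerate}[(1)]
\item the interval $[C_\zeta(i(\zeta)),\zeta)$ is contained in the zone and misses $C_\ga$ for all $\ga\in d$;
\item if $K\in\A$ meets this interval, then $\zeta\in K$;
\item auxiliary levels in the same $Q$-gap belong to the same set $L(\zeta)$.
\end{enumerate}}

\begin{proof}
Let $K_0\ni\zeta$ satisfy $i_{K_0}=i(\zeta)$. It is cofinal in $\bg$. By Lemma \ref{geo}(4) we have $o(\bg)<\sup Y_Q$, so $\ga_0<\om_3$, and also $Q\cap C_{\bg}\subseteq K_0$. Let $\be_0=\min(C_{\ga_0}\setm\zeta)$. The walk from $\be_0$ to $\zeta$ lies in $K_0\cap Q$. Since $\zeta$ is long, for $\de=\ga_0$ and for each $\de>\zeta$ on this walk, $C_\de\cap\zeta$ is bounded by an element of $K_0\cap Q\cap\zeta$. By Lemma \ref{geo}(1), $K_0\cap Q\cap\zeta\subseteq C_\zeta(i(\zeta))$. So the walk from $\ga_0$ to any point of the interval passes through $\be_0$ and through $\zeta$.

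The set $C_{\ga_0}\cap\zeta$ contains the copy of $\bg$, which lies in the zone. Together with (Z2), this gives (1). If $K\in\A$ contains a point $\xi$ of the interval, then $K$ is cofinal in $\bg$, and so it contains $\be_0$. Hence it contains the walk from $\be_0$ to $\xi$, and (2) follows. Finally, if $\xi\in L(\zeta)$, then $\zeta=\xi^*$ when $\xi^*$ is long, and otherwise $\zeta$ is the last step before $\xi^*$ on the walk from $\ga_0$. This gives (3).
\end{proof}

\step{The amalgam.}
Let $\widehat X$ consist of $X\cup X'$ together with an {\em auxiliary point} $\langle y,\xi\rangle$, an ordinary point of level $\xi$, for each auxiliary $\xi$ and each ordinary $y\in X'$ of level $\xi^*$. We agree that $\langle*,\xi\rangle=*$. We define three maps, each of which sends $*$ to $*$.
\begin{itemize}
\item Put $\pi(u)=\pi_Q(u)$ for non-root ordinary $u\in X$, and $\pi(\langle y,\xi\rangle)=y$.
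\item If $u\in X$ is ordinary with level in the $Q$-gap $[\bg,\ga_0)$, put $s(u')=\pi(u)^{\bg}$. This is a point of $X$ of level $\bg$, or $*$.
\item If $\xi\in L(\zeta)$ and $y\in X'$ has level $\zeta$, let $\sigma_\xi(y)$ be the point $y^{\xi^*}$ of $r$, or $y$ itself when $\xi^*=\zeta$. Thus $w'_\zeta(\sigma_\xi(y))=y$.
\end{itemize}

We define a system $\widehat w$ on $\widehat X$ by giving its values for ordinary $u$ of level $\al\in C_{|t|}$.
\begin{enumerate}[(A1)]
\item If $u$ and $t$ both come from $q$, or both come from $r$, use $w$ or $w'$.
\item If $t$ is a target of $r$ and $\al\notin Q$, put $\widehat w_t(u)=w'_t(\pi(u))$.
\item If $t$ is a target of $q$ and $u$ is new, put $\widehat w_t(u)=w_t(s(u))$.
\item Let $t=\xi\in L(\zeta)$. If $\al$ is in the $Q$-gap of $\xi$, then $u=\langle y,\al\rangle$ for some $y$, and we put $\widehat w_\xi(u)=\langle y,\xi\rangle$. Otherwise put $\widehat w_\xi(u)=\langle\sigma_\xi(\widehat w_\zeta(u)),\xi\rangle$.
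\end{enumerate}
For root $t$, rules (A2) and (A3) agree with (A1), because $q$ is flat for $Q$. By Claim 1(1), an auxiliary level never belongs to $C_{|t|}$ for a target $t$ of $q$. So all cases are covered.

\step{Claim 2.}
{\em The formulas in {\em (A1)--(A3)} hold for all $\al<|t|$. Moreover, $\widehat w_t(\langle y,\xi\rangle)=\widehat w_t(y)$ for every target $t$ of $q$. Hence $\widehat X$ extends both $X$ and $X'$.}

\begin{proof}
For (A1), note that $d$ and $d'$ are closed under walks.

For (A2), let $\ga_0=n_Q(\al)$ and $\be=\min(C_{\ga_0}\setm\al)$. By ($\dagger$), the walk from $|t|$ to $\al$ follows the walk to $\ga_0$, which lies in $d'$, as far as some $\ga_1\trianglerighteq\ga_0$, and then goes to $\be$. We have $\pi(\widehat w_\be(u))=\pi(u)$. Now apply (A2) at the step from $\ga_1$ to $\be$, and (W) in $r$.

For (A3), let $u=v'$ lie in the zone of $[\bg,\ga_0)$. By (Z2) and ($\dagger$), the walk from $|t|$ to $\al$ follows the walk to $\bg$, which lies in $d$, as far as some $\ga_1\trianglerighteq\bg$. It then goes to $\be=\min(C_{\bg}\setm\al)$. If $\ga_0<\om_3$, then $\be$ is the copy of $\min(C_{\ga_0}\setm\lev(v))$, and hence $s(\widehat w_\be(u))=s(u)$. Apply (A3) at the step from $\ga_1$ to $\be$, and (W) in $q$. If $\ga_0=\om_3$, then $s$ has value $*$ on all new ordinary points of the zone, and the zone has no auxiliary levels. So both sides are $*$.

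If $\xi\in L(\zeta)$, then the walks from $|t|\in d$ to $\xi$ and to $\xi^*$ enter the zone at the same level $\be_0\in d'$, and $\be_0\ge\zeta$. The second assertion now follows from (A2).

So over $X'$, an ordinary point outside $X'$ has the type of $\pi(u)$. Over $X$, a new ordinary point $u$ has the type of $s(u)$, and $\langle y,\xi\rangle$ has the type of $y$. A side point belongs to no cone but its own.
\end{proof}

\step{Claim 3.}
{\em $\widehat w$ is flat for every $K\in\A\cup\A'$.}

\begin{proof}
Let $u$ be ordinary of level $\al\notin K$, and let $\be=n_K(\al)$. We check (F1) for $\al\in C_{|t|}$ and (F2) for $\al\in C_\be$. In (F1), $\be$ is then a limit point of $C_{|t|}$.

\step{Case 1.} $K\in\A'$.

If $u\in X'$, use the flatness of $r$. Otherwise $u$ has the same values as $\pi(u)$ at all targets in $Q$. Here $\pi(u)$ is $*$, or lies in the $K$-gap of $\al$, or has level $\be$. So the flatness of $r$ applies again.

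\step{Case 2.} $K\in\A$, and the targets in question are targets of $q$.

If $u\in X$, use the flatness of $q$. Otherwise $u$ is new, and $\al\in Q\cap C_{\bg}$, where $\bg$ is the upper end of the zone of $\al$. As $\al\notin K$, Lemma \ref{geo}(4) and (Z1) show that $K$ misses the zone. So $\be=n_K(\bg)\in d$, and we apply the flatness of $q$ to $s(u)$.

\step{Case 3.} $K\in\A$, and $t\in K$ is a new target.

Then $Q$ is countable and $\ep_Q\le\ep_K$. Put $\ga=|t|$. By Lemma \ref{geo}, $Q\cap C_\ga\subseteq K$ unless $\ga$ is long and $Y_Q\not\subseteq Y_K$. In that exceptional case $t=\ga$ is critical, and $C_\ga(j)\in K$ for $j\in Y_Q\cap i_K$. Since $C_\ga(i_K)$ lies in the zone of $\ga$ by Claim 1(1), in every case
\begin{equation}\tag{$\ddagger$}
\text{$K$ contains all root levels in $C_\ga$.}
\end{equation}

Consider (F2), so that $\ga=\be$. We may assume that $\be$ is not long, since otherwise there is only one target of level $\be$. Then $Q\cap C_\be\subseteq K$, and so $n_Q(\al)=\be$. If $\be$ is new, (A2) gives (F2). If $\be$ is root, then $u\in X$. All new targets of level $\be$ take the value $*$ at $u$ by (A2), and we use the flatness of $q$.

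Now consider (F1). Suppose first that $Q\cap[\al,\be)=\emptyset$, and put $\al^*=n_Q(\al)$. If $\be=\al^*$, use (A2). So assume that $\be<\al^*$.

If $\al=C_\zeta(j)\in L(\zeta)$, then $\be=C_\zeta(n_K(j))\in L(\zeta)$. By (A4), $\pi(\widehat w_\be(u))=\pi(u)$, and we are done by (A2).

If $\al\in d$, then $\al^*$ is root, and so $\al^*\in K$ by ($\ddagger$) or because $\al^*=\ga$. Hence $w_{\al^*}(w_\be(u))=w_{\al^*}(u)$ by the flatness of $q$. If $\ga>\al^*$, then by (A2) the two sides of (F1) are determined by these equal points. If $\ga=\al^*$, then $t$ is a new side point and both sides are $*$.

Suppose next that $Q$ meets $[\al,\be)$. Then $C_\ga(j)\in[\al,\be)$ for some $j\in Y_Q\setm Y_K$. So $t=\ga$ is critical and $\be=C_\ga(n_K(j))$. We have $n_K(j)\in R$ and $n_K(j)>i_K$. Also $n_K(j)\notin Q$, by Lemma \ref{geo}(3). Thus $\be\in L(\ga)$, and $\al$ is not in the $Q$-gap of $\be$. By (A4) and (A2),
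$$\widehat w_\ga(\widehat w_\be(u))=w'_\ga(\sigma_\be(\widehat w_\ga(u)))=\widehat w_\ga(u).$$

\step{Case 4.} $K\in\A$, and $t=\xi\in L(\zeta)$.

Only (F1) needs a proof. By Claim 1(2) we have $\zeta\in K$, and so $\widehat w_\zeta(\widehat w_\be(u))=\widehat w_\zeta(u)$ by Case 3. If $\be$ is not in the $Q$-gap of $\xi$, then (F1) follows from the second clause of (A4). If $\be$ is in that gap, then $\be\in L(\zeta)$ as in Case 3, and $\sigma_\be=\sigma_\xi$. So $\widehat w_\be(u)$ and $\widehat w_\xi(u)$ have the form $\langle y,\be\rangle$ and $\langle y,\xi\rangle$ with the same $y$. Now use the first clause of (A4).
\end{proof}

By Claims 2 and 3, $\langle\A\cup\A',\widehat X,\widehat w\rangle$ is a common extension of $q$ and $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trunk}]
Let $p\in Q^*$, where $Q=Q^*\cap\la$ is a countable model. Adding $Q$ to $\A_p$ gives a condition, and this condition is $Q^*$-generic by Lemma \ref{amal}. So $\om_1$ is preserved. If $Q$ is an uncountable model, Lemma \ref{amal} shows that every maximal antichain in $Q^*$ is contained in $Q^*$. So the $\om_2$-c.c.\ holds.

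Let $X$ be the union of the cone systems in a generic filter. Each of these is full in $X$. By Lemma \ref{shadow} and genericity, $X$ also satisfies condition (ii) of Lemma \ref{top}. Let $E$ be the set of side points. Since no cone contains a side point other than its top, $E$ is closed and discrete. Admissibility follows from (W), because $C_{\xi+1}=\{\xi\}$.
\end{proof}

\section{Construction of an LCS space along a Kurepa tree}

The space of Section 3 has no side points at long levels, and by Proposition \ref{nec} it cannot have them. Jumps at cofinality $\om_2$ will come from the next theorem.

\begin{theorem}\label{kurepa}
Assume {\em (H)}. Let $T$ be a rooted tree of height $\om_2$, with levels $T_\al$ of size $\le\om_1$, that does not split at limit levels. Let $B$ be a set of $\la$ cofinal branches of $T$. Then there is an $\om_1$-preserving $\om_2$-c.c.\ partial order of size $\la$ that adds an admissible LCS space $X$ of height $\om_2+1$ with $I_\al(X)=T_\al\times\om$ for $\al<\om_2$ and $I_{\om_2}(X)=B\times\om$.
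\end{theorem}

\begin{proof}
We regard the members of $B$ as nodes of height $\om_2$. We code all nodes by ordinals below $\la$, and add the resulting tree to $\mathfrak A$. Any two nodes have a meet. A point $(t,n)$ lies {\em on} the node $t$, and its level is the height of $t$.

A condition consists of a finite set $\A$ of countable models and a finite cone system $X$ of such points, subject to the following requirements:
\begin{enumerate}[(K1)]
\item the points of $U(x)\setm\{x\}$ lie on nodes below the node of $x$;
\item distinct points on the same node have disjoint cones;
\item if the node of $x$ is an immediate successor of $t$, then $U(x)\setm\{x\}$ is the union of the cones $U(u)$ with $u\in U(x)$ on $t$;
\item $X\cap K$ is full in $X$ for every $K\in\A$.
\end{enumerate}
The order is as in Section 3. In (K4), we write $\pi_K(u)$ for the element of $(X\cap K)\cup\{*\}$ that has the same type as $u$ over $X\cap K$.

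If $K$ is an uncountable model, then $X\cap K$ is automatically full. Indeed, the only nodes of $K$ above a node outside $K$ are branches, and there is at most one such branch. Now use (K2).

Any point can be added to a condition. Suppose that $t$ is below the node of $x\in X$. Then we can add a point on $t$ that has the type of $x$ over $X$, as follows. Take a finite chain of nodes, with least element $t$ and greatest element the node of $x$, that contains the immediate predecessor of each of its successor nodes other than $t$. Put a new point on each node of the chain except the last. Give these points the type of $x$ over $X$, and put each of them in the cones of the higher new points. Then (K1)--(K4) are preserved.

So, as in Section 3, it is enough to prove the statement of Lemma \ref{amal} for this partial order. Let $q=\langle\A,X\rangle\in D$ and $Q$ be as there. If $K\in\A$ is not small, then $Q$ is countable; put $i_K=\sup(Y_K\cap Y_Q)$. By Lemma \ref{geo}(3), a node of $T\cap Q$ belongs to $K$ if and only if its height is $<i_K$. At most one branch in $K\cap Q$ passes through a given node of height $\ge i_K$.

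Hence we can choose a copy $r=\langle\A',X'\rangle\in D\cap Q^*$ of $q$, preserving the tree order, with two properties. First, the new nodes avoid the small members of $\A$. Second, if $K\in\A$ is not small, then no new branch in $K$ passes through the node of a root point of level $\ge i_K$.

Write $\pi=\pi_Q$. On $X\cup X'$ keep the cones of $q$ and of $r$, and for non-root $u,x\in X$ put
$$u'\in U(x)\iff\pi(u)\in U(x),\qquad u\in U(x')\iff\pi(u)\in U(x').$$
Then $u'$ has the type of $\pi(u)$ over $X$, and $u$ has the type of $\pi(u)$ over $X'$. It follows that the amalgam extends $X$ and $X'$ and satisfies (K1)--(K3). It also follows that (K4) holds for $K\in\A'$ and for small $K\in\A$, since these models contain points of only one of $X$ and $X'$, apart from root points.

Let $K\in\A$ be not small. Our choice of $r$ gives the following.

\vspace{1mm}
\noindent ($\star$) If $y'\in K$ is new and $\tau\in U(y')$ is root, then $\tau$ has level $<i_K$.

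\step{Case 1.} $u\in X$.

Let $v=\pi_K(u)$, computed in $q$, and let $y'\in K$ be new. If $u$ or $v$ belongs to $U(y')$, then by ($\star$) one of $\pi(u)$ and $\pi(v)$ has level $<i_K$. All root points of level $<i_K$ lie in $K$, and $u$ and $v$ have the same type over them. As $\pi(u)$ is the lowest root point whose cone contains $u$, and likewise for $v$, we get $\pi(u)=\pi(v)$. So $u$ and $v$ have the same type over all points of the amalgam that lie in $K$.

\step{Case 2.} $u'$ is new and $u'\notin K$.

Then $u'$ has level $\ge i_K$. Let $\tau=\pi(u)$. By ($\star$), $\tau$ lies in the cone of no new point of $K$. If the same is true of $u'$, then $u'$ and $\tau$ have the same type over the points in $K$, and Case 1 applies.

Otherwise $u'\in U(y')$ for a new $y'\in K$. Then $y'$ lies on a branch $b$, and by (K2) it is the only point of $X'\cap K$ whose cone contains $u'$. Suppose that also $u'\in U(x)$ for some $x\in X\cap K$. Then $x$ is not root, and so $\tau\in U(x)$ lies on a node of $T$ above the node of $u'$. By the choice of $r$, this node is not on $b$. Hence the meet of $b$ with the node of $x$ equals the meet of $b$ with the node of $\tau$. This meet belongs to $K\cap Q\cap T$ and has height $\ge i_K$, a contradiction. So the type of $u'$ over the points in $K$ is $\{y'\}$, which is the type of $y'$.

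\vspace{1mm}
Thus (K4) holds for $K$, and $q$ and $r$ are compatible.
\end{proof}

\section{A stepping up theorem}

The results of this section are proved in ZFC. The first one stretches an admissible space. The second one places new spaces on top of side points.

\begin{theorem}\label{up}
Let $X$ be an admissible LCS space of height $\kappa$. Let $\langle\eta_\xi:\xi<\kappa\rangle$ be a continuous increasing sequence of ordinals with $\eta_0=0$. Suppose that for $\xi+1<\kappa$ there is a thin space of height $\de_\xi=\otp[\eta_\xi,\eta_{\xi+1})$. Then there is an LCS space $X^+$ with
$$I_{\eta_\xi}(X^+)=I_\xi(X),\qquad|I_\al(X^+)|=\om\cdot|I_{\xi+1}(X)|\quad\text{for }\eta_\xi<\al<\eta_{\xi+1},$$
and with no other levels. If $E\subseteq X$ is closed and discrete, and misses $I_{\xi+1}(X)$ whenever $\de_\xi>1$, then $E$ is closed and discrete in $X^+$.
\end{theorem}

\begin{proof}
For $y\in I_{\xi+1}(X)$, write $U(y)\setm\{y\}$ as a disjoint union of cones $U_y(u)$ on points $u\in D_y\subseteq I_\xi(X)$. Let $Z_y$ be the one-point compactification of a thin space of height $\de_\xi$. Identify its isolated points with $D_y$, and its point at infinity with $y$. Define $r_y:X\setm\{y\}\to Z_y$ by sending $U_y(u)$ to $u$ and all other points to $y$. This map is locally constant.

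Let $X^+$ be the set of all $(x,\langle z_y\rangle_y)\in X\times\prod_yZ_y$ such that $z_y=r_y(x)$ for $y\ne x$, and $z_x\notin D_x$ if $x$ has a successor level. This set is closed, so the projection $\varphi:X^+\to X$ is perfect and $X^+$ is locally compact. The fibre of $y$ is a copy of $Z_y\setm D_y$ if $y$ has a successor level, and the other fibres are singletons. Identify each $x\in X$ with the top point of its fibre. Then each $Z_y$ is a subspace of $X^+$.

Assign the ordinal $\eta_\xi$ to the points of $I_\xi(X)$, and assign $\eta_\xi+\be$ to the points of $I_\be(Z_y)$ for $y\in I_{\xi+1}(X)$. Every point has a neighbourhood in which all other points have smaller ordinals. For $x\in X$, take the preimage of a cone under $\varphi$. For $z\in Z_y\setm X$, take the preimage of a cone under the $y$-th coordinate map.

Every point is also in the closure of the points with any given smaller ordinal. This follows by induction, using the subspaces $Z_y$ and the fact that a point $x\in X$ of limit level has a neighbourhood base of preimages under $\varphi$. So the assigned ordinals are the levels. For the last statement, note that $\varphi^{-1}[E]=E$.
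\end{proof}

\begin{lemma}\label{attach}
Let $X$ be an LCS space, and let $E\subseteq X$ be closed and discrete with $|E|\le2^\om$. For $e\in E$, let $Z_e$ be an LCS space with $|I_0(Z_e)|=\om$. Then there is an LCS space $Y$ whose underlying set is the disjoint union of $(X\setm E)\times\om$ and the sets $Z_e$, and in which:
\begin{itemize}
\item $(x,n)$ has the level that $x$ has in $X$;
\item the points of $I_\be(Z_e)$ have level $\al+\be$, where $e\in I_\al(X)$;
\item if $E_e$ is closed and discrete in $Z_e$ for each $e$, then $\bigcup_eE_e$ is closed and discrete in $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose cones $U(e)$ with $U(e)\cap E=\{e\}$, and an almost disjoint family $\{A_e:e\in E\}$ of infinite subsets of $\om$. Identify $I_0(Z_e)$ with $\{e\}\times A_e$. Let $Y_e$ be obtained from $Z_e$ by replacing each isolated point $(e,n)$ with the compact open set $U(e)\times\{n\}$. Then $Y_e$ is an LCS space with the stated levels.

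Glue the spaces $Y_e$ and $(X\setm E)\times\om$ along their common open parts. For $e\ne e'$, the intersection $Y_e\cap Y_{e'}=(U(e)\cap U(e'))\times(A_e\cap A_{e'})$ is compact. Also, $Y_e$ meets each compact open subset of $(X\setm E)\times\om$ in a compact set. So the glued space is Hausdorff, and it is as required.
\end{proof}

In this situation we say that $Z_e$ has been {\em attached at} $e$.

\section{Cardinal sequences of length $<\om_4$}

In this section we prove Theorem \ref{main}. Start from $L$. First add a tree $T$ as in Theorem \ref{kurepa}, with $\la$ cofinal branches, by the usual $\om_2$-closed $\om_3$-c.c.\ forcing. Then add a Kurepa tree on $\om_1$ with $\la$ branches, by the usual $\om_1$-closed $\om_2$-c.c.\ forcing. Cardinals are preserved, $\la^{\om_1}=\la$, and (H) holds. Now force with the partial order of Theorem \ref{kurepa}, and after that with the partial order of Theorem \ref{trunk}. Neither step destroys (H) or changes cofinalities.

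Counting names gives $2^\om\le\la$ in the final model. The space of Theorem \ref{trunk} has $\om$ isolated points and $\la$ points of level $1$, so $2^\om=\la$. We work in this model from now on.

We first note that there are thin spaces of every non-zero height $\eta<\om_4$. We argue by induction on $\eta$. If $\eta=\be+1>1$, take the sum of $\om$ copies of the one-point compactification of a thin space of height $\be$. If $\eta$ is a limit ordinal, apply Theorem \ref{up} to the first $\cf(\eta)$ levels of the thin space of Theorem \ref{trunk}. So Theorem \ref{up} applies to every continuous increasing sequence bounded in $\om_4$.

\begin{lemma}\label{univ}
For every $\eta<\om_4$ there is an LCS space $X$ with a closed discrete set $E$ of non-isolated points such that all levels of $X\setm E$ are countable, and $E$ has $\la$ points of level $\be$ for every non-zero $\be<\eta$ with $\cf(\be)\le\om_1$.
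\end{lemma}

\begin{proof}
Let $\langle\eta_\xi:\xi<\om_3\rangle$ be a continuous increasing sequence in $\om_4$ with $\eta_0=0$. In the space of Theorem \ref{trunk}, delete the side points of level $\xi+1$ unless $\eta_{\xi+1}=\eta_\xi+1$, and apply Theorem \ref{up}. We obtain a pair $(X,E)$ such that the levels of $X\setm E$ are countable. The set $E$ has $\la$ points of level $\eta_\xi$ whenever $\xi$ is a limit ordinal of cofinality $\le\om_1$, and $\la$ points of level $\eta_{\xi+1}$ whenever $\eta_{\xi+1}=\eta_\xi+1$.

We prove the lemma by induction on $\eta$. Any single non-zero $\be$ with $\cf(\be)\le\om_1$ can be made one of the levels just listed. So the successor step follows by taking a topological sum.

Suppose that $\eta$ is a limit ordinal. Choose the sequence so that $\langle\eta_\xi:\xi<\cf(\eta)\rangle$ is cofinal in $\eta$ and $\eta_{\xi+1}=\eta_\xi+1$ for even $\xi$. For each even $\xi<\cf(\eta)$, take the space given by the induction hypothesis for $\otp(\eta_\xi,\eta_{\xi+2}]$, and keep only its levels below this ordinal. Attach it at one point of $E$ of level $\eta_\xi+1$. At every other point of $E$ attach a countably infinite discrete space. Let the new set $E$ be the union of these discrete spaces and of the distinguished subsets of the other attached spaces. By Lemma \ref{attach}, this pair is as required.
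\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ satisfy (a)--(c), and write $J=J_f$.

\step{Claim.}
{\em There are ordinals $a(\be)<\be$, for $\be\in J$, such that every ordinal lies in only finitely many of the intervals $[a(\be),\be]$.}

\begin{proof}
We prove this for $J\cap\ga$ by induction on $\ga\le\eta$. The successor step adds at most one interval. If $\ga$ is a limit ordinal, then some club of $\ga$ misses $J$. For $\cf(\ga)=\om_3$ this is (c). For $\cf(\ga)\le\om_2$, take a club of order type $\cf(\ga)$ whose non-limit points are successor ordinals. Apply the induction hypothesis between consecutive points of the club, raising each $a(\be)$ above the preceding point of the club.
\end{proof}

Raising $a(\be)$ further, we may assume that it is a successor ordinal and that $f\ge\ell_f(\be)$ on $[a(\be),\be)$.

Let $(X,E)$ be given by Lemma \ref{univ}, cut down to its first $\eta$ levels. To {\em place} a space $Z$ at level $\al$ means to attach it at a point of $E$ of level $\al$, or, if $\al=0$, to add it as a topological summand. We place the following spaces, using a different point of $E$ each time, and we delete the unused points of $E$.

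\step{Type 1.}
Let $\nu<\la$, and let $I$ be a maximal interval of $\{\al<\eta:f(\al)>\nu\}$. Remove the least element of $I$ if it has cofinality $\ge\om_2$, and call the remaining interval $I'$. If $I'\ne\emptyset$, place a thin space of height $\otp(I')$ at level $\min I'$.

\step{Type 2.}
Let $\be\in J$ have cofinality $\om_2$. By (a), $f\ge\om_1$ on $[a(\be),\be)$. Apply Theorem \ref{up} to the space of Theorem \ref{kurepa}, so that its top level becomes level $\otp[a(\be),\be)$. Keep only $f(\be)$ of the top points. The resulting space has $\om$ isolated points, and all its levels below the top have size $\le\om_1$. Place it at level $a(\be)$.

\step{Type 3.}
Let $\be\in J$ have cofinality $\om_3$. By (a) and (b), $\ell_f(\be)=\om_2$ and $f(\be)=\om_3$. Choose an increasing sequence $\langle a_\xi:\xi<\om_3\rangle$ of successor ordinals above $a(\be)$ that is cofinal in $\be$. For each $\xi$, place a thin space of height $\otp[a_\xi,\be]$ at level $a_\xi$.

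\vspace{2mm}
Let $Y$ be the resulting LCS space. It has no points of level $\ge\eta$. Fix $\al<\eta$. The part coming from $X\setm E$ contributes at most $\om$ points to $I_\al(Y)$. The spaces of Type 1 contribute at most $\om$ points for each $\nu<f(\al)$, and none for other $\nu$. By the Claim, spaces of Types 2 and 3 contribute for only finitely many $\be$, and each such $\be$ contributes at most $f(\al)$ points. So $|I_\al(Y)|\le f(\al)$.

If $\al\in J$, the spaces of Type 2 or 3 for $\be=\al$ give $f(\al)$ points of level $\al$. If $\al\notin J$, then $\al$ belongs to one of the intervals $I'$ for every $\nu<f(\al)$. So the spaces of Type 1 give $f(\al)$ points of level $\al$. Thus $Y$ has height $\eta$ and cardinal sequence $f$.
\end{proof}

\end{document}
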